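\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[vmargin=3cm,hmargin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\mathrm{id}}
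\newcommand{\sh}[1]{\langle #1\rangle}

\title{\textbf{Linear Volume Growth for Hamiltonian Diffeomorphisms of Tori}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi\neq\id$ be a Hamiltonian diffeomorphism of a linear symplectic torus of any dimension. We prove that the volume of the graph of $\varphi^k$ grows at least linearly in $k$, which is the optimal rate.
\end{abstract}

\section{Introduction}

A theorem of Polterovich and Sikorav \cite[Theorem 1.1.B]{Pol} says that the iterates of a Hamiltonian diffeomorphism $\varphi\neq\id$ of the two-torus stretch at a definite rate: there is a $c>0$ with
$$\Gamma_k(\varphi):=\max_z\Vert d\varphi^k(z)\Vert\geq ck,\quad\forall k\geq1 .$$
The proof starts from two fixed points of different action, which are supplied by the spectral invariants of Schwarz \cite{Sch}. An arc joining them and its $k$-th image enclose a symplectic area proportional to $k$, and an isoperimetric inequality turns this area into length.

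On $T^{2n}$ with $n\geq 2$ the available isoperimetric inequality is quadratic, and the argument only gives $\Gamma_k(\varphi)\geq c\sqrt k$ \cite[1.4.B]{Pol}. Whether growth slower than linear can occur on a manifold with $\pi_2=0$ was left open by Polterovich \cite[1.4.C]{Pol}. Frauenfelder and Schlenk \cite{FS} measure growth through the volumes of submanifolds. They obtain the sharp exponent $1$ on exact convex manifolds, while for tori of dimension at least four they record the exponent $1/2$. As far as we know, no larger exponent has been obtained on these tori, for volumes of any dimension. We settle the problem for the volume of the graph $\gr(\varphi^k)\subseteq T^{2n}\times T^{2n}$.

\begin{maintheorem}
Let $T^{2n}$, $n\geq1$, carry a translation invariant symplectic form, and let $\varphi\neq\id$ be a Hamiltonian diffeomorphism. Then there is a $c>0$ such that
$$\vol\big(\gr(\varphi^k)\big)\geq ck,\quad\forall k\geq1.$$
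Equivalently, $\int_{T^{2n}}\Vert\bigwedge^n d\varphi^k\Vert$ grows at least linearly in $k$.
\end{maintheorem}

No assumption is made on the fixed points, and a shear shows that the rate is optimal. For $n=1$ the theorem replaces the maximum of $\Vert d\varphi^k\Vert$ in the Polterovich--Sikorav theorem by its average. In general it produces, for each $k$, a flat $n$-dimensional subtorus whose image under $\varphi^k$ has volume at least a constant times $k$; see Corollary \ref{cor}.

Here is how the proof goes. We view the graph of $\varphi^k$ as a Lagrangian $L_k\subseteq T^*T^{2n}$ with generating function $F_k$, and compare the \textbf{spectral invariants} $c_\pm(F_k)$ with $k\,c_\pm(F_1)$. If they keep pace, the spectral norm $\gamma=c_+-c_-$ grows linearly, and we conclude with the inequality
$$\gamma(F_k)\leq C\cdot\vol(L_k)$$
of Theorem \ref{thm gamma}. This is a version of Viterbo's spectral bound in which the volume replaces the distance from the zero section.

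Otherwise we may assume $c_-(F_m)>m\,c_-(F_1)$ for some $m$. For a large prime $p$ we pack the cycle $\Z/p$ with blocks of length $m$ and gain action on each block. No such packing is $\Z/p$-invariant. However, there are equivariant families of packings whose dimension is proportional to $p$ and which leave few sites uncovered. Playing these against the fixed set of the $\Z/p$-action, we find a class that persists over an action interval of fixed length, in a degree whose distance from the Thom class is proportional to $p$ (Proposition \ref{prop key}). Since $L_k$ is embedded, its \textbf{sheaf quantization} cannot split, and this forces persistent classes in every window of intermediate degrees. By a Crofton inequality each window costs a definite amount of volume (Theorem \ref{thm degree}). The prime number theorem takes us from primes to all $k$.

Several of the ingredients have a history. Smith theory for prime iterates was developed by Seidel \cite{Sei} and Shelukhin--Zhao \cite{SZ}, and with generating functions by Allais \cite{All}. Rebuilding a long loop one piece at a time goes back to Bangert \cite{Ban}. Bounding volume by counting persistent intersections is due to \c Cineli, Ginzburg and G\"urel \cite{CGG}; see also Viterbo \cite{Vit00}. Viterbo's spectral bound for tori was proved in \cite{She,GV,Vit22}, and the last step in the proof of Theorem \ref{thm gamma} adapts the averaging over translations of Guillermou and Vichery \cite{GV}. The sheaf framework is that of Tamarkin \cite{Tam} and Guillermou \cite{Gui}, and the idea of playing a splitting against the endomorphisms of the quantization comes from \cite{Gui}.

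\begin{remark}
For $n\geq2$ the Main Theorem does not decide whether the norm $\Gamma_k(\varphi)$ itself grows linearly, since the volume might be gained by stretching $n$ directions at the rate $k^{1/n}$. That form of Polterovich's problem remains open, and we do not treat other aspherical manifolds.
\end{remark}

\section{Graphs and Generating Functions}\label{sec gf}

Let $V=\R^{2n}$, $\Pi=2\pi\Z^{2n}$ and $T=V/\Pi$, and let $\omega$ be a constant symplectic form on $V$. We give $T^*T=T\times V^*$ the flat metric and write its points as $(q,\xi)$.

\begin{definition}
Let $W$ be a finite dimensional vector space and $E=T\times W$. A smooth function $F\colon E\to\R$ is \textbf{admissible} if
$$F(q,\eta)=Q(\eta)+b(q,\eta),$$
where $Q$ is a non-degenerate quadratic form and $b$, $db$ are bounded. We denote the index of $Q$ by $\nu$. We say that $F$ \textbf{generates} $L\subseteq T^*T$ if $0$ is a regular value of $\partial_\eta F$ and $(q,\eta)\mapsto(q,\partial_qF)$ maps $\{\partial_\eta F=0\}$ diffeomorphically onto $L$. The index of $\partial^2_\eta F$ then defines a function $\mu\colon L\to\Z$.
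\end{definition}

\begin{convention}
Cohomology is sheaf cohomology with coefficients in a field $\K$. The constants in Section \ref{sec sheaves} do not depend on $\K$.
\end{convention}

Put $E^t=\{F\leq t\}$, and let $E^{-\infty}$ stand for $E^t$ with $t\ll0$. Write $Q=|\eta^+|^2-|\eta^-|^2$. For large $r_0$, the function $F$ strictly decreases to $-\infty$ along the rays $s\mapsto(q,\eta^+,s\eta^-)$ in the region $\{|\eta^-|\geq r_0\}$. The part of $E^t$ in this region is thus a bundle of closed half-lines. It has no compactly supported cohomology and it retracts onto $E^{-\infty}$. The rest of $E^t$ is relatively compact. Therefore
$$H^*(F,t):=H^*(E^t,E^{-\infty})\cong H^*_c(E^t),$$
compatibly with restriction to lower levels. For $t\gg0$ this group is $H^*(T)\cdot\theta$, where $\theta$ is the Thom class, of degree $\nu$. With $o\in H^{2n}(T)$ a generator, set
$$c_-(F)=\sup\{t\mid\theta=0\text{ in }H^*(F,t)\},\qquad c_+(F)=\sup\{t\mid o\cdot\theta=0\text{ in }H^*(F,t)\}.$$
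We use two results of Viterbo \cite{Vit92}: $c_+(F)=-c_-(-F)$, and $\gamma(F):=c_+(F)-c_-(F)$ is positive if $F$ generates a Lagrangian other than the zero section.

Let $\varphi$ be a Hamiltonian diffeomorphism of $T$ and $\Phi\colon V\to V$ the lift determined by a Hamiltonian isotopy. We lift products and inverses accordingly. The set
$$L(\varphi)=\Big\{\Big(\tfrac12(z+\Phi z),\ \omega(\Phi z-z,\cdot)\Big)\ \Big|\ z\in V\Big\}\Big/\Pi\ \subseteq\ T^*T$$
is an embedded Lagrangian torus, Hamiltonian isotopic to the zero section. It arises from the graph of $\Phi$ by a fixed linear isomorphism, so $\vol(L(\varphi))$ and $\vol(\gr\varphi)$ agree up to factors independent of $\varphi$. If $F$ generates $L(\varphi)$, then $-F$ generates $L(\varphi^{-1})$.

We need the composition formula in midpoint coordinates, which is familiar from the Weyl calculus. For odd $k$ and $w\in V^k$ put
$$q_k(w)=w_1-w_2+\dots+w_k,\qquad P_k(w)=2\sum_{i<j}(-1)^{i+j+1}\omega(w_i,w_j).$$

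\begin{lemma}\label{lem comp}
Let $k$ be odd.
\begin{enumerate}[(i)]
\item $P_k$ is invariant under cyclic shifts and changes sign when the order of the $w_i$ is reversed. Its kernel is the diagonal $V\subseteq V^k$, and its index is $n(k-1)$.
\item If $w_B$ is a block of $m$ consecutive entries of $w$, with $m$ odd, then
$$P_k(w)=P_m(w_B)+P_{k-m+1}(\dots,q_m(w_B),\dots),$$
where in the last term the block is replaced by the single entry $q_m(w_B)$.
\item If $F^j\colon T\times W_j\to\R$ is admissible and generates $L(\varphi_j)$, then the function
$$P_k(w)+\sum_{j=1}^kF^j(w_j,\eta_j)\quad\text{on}\quad (V^k/\Pi)\times\prod_jW_j$$
is admissible and generates $L(\varphi_k\circ\dots\circ\varphi_1)$. Here $\Pi$ acts diagonally, and $V^k/\Pi$ is identified with $T\times(V^k/V)$ by means of $q_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two symmetries and (ii) follow by comparing coefficients. Given $w\in V^k$ and $\xi\in V^*$, there are unique $z_0,\dots,z_k\in V$ with $w_j=\frac12(z_{j-1}+z_j)$ and $\xi=\omega(z_k-z_0,\cdot)$. They satisfy $q_k(w)=\frac12(z_0+z_k)$, and the alternating sums in $\partial_{w_j}P_k$ telescope to
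$$\partial_{w_j}P_k=\omega(z_{j-1}-z_j,\cdot)+(-1)^{j+1}\xi .$$
Taking $\xi=0$ identifies the kernel. The sign change under reversal shows that the signature vanishes, which gives the index.

By the same formula, the differential of the function in (iii) equals $q_k^*\xi$ precisely when
$$\partial_{\eta}F^j=0,\qquad\partial_{q}F^j=\omega(z_j-z_{j-1},\cdot),\qquad j=1,\dots,k .$$
Given $z_{j-1}$, the $j$-th pair of equations has a unique solution $(z_j,\eta_j)$. It is non-degenerate and satisfies $z_j=\Phi_j(z_{j-1})$. This proves (iii).
\end{proof}

If $\varphi$ comes from a $C^1$-small isotopy, $L(\varphi)$ is the graph of an exact one-form. Cutting an isotopy into an odd number of short pieces, as in \cite{Cha}, we see that every $L(\varphi)$ is generated by an admissible function $F$. For odd $k$ we define
$$F_k(w,\eta)=P_k(w)+\sum_{j=1}^kF(w_j,\eta_j)\quad\text{on}\quad E_k=(V^k/\Pi)\times W^k .$$
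This function generates $L(\varphi^k)$. Its quadratic part $Q_k=P_k+\sum_jQ(\eta_j)$ is non-degenerate on $W_k:=(V^k/V)\times W^k$, of index
$$\nu_k=k(\nu+n)-n .$$
Reversing the order of the entries identifies $(-F)_k$ with $-F_k$.

\section{Sheaves and Volume Estimates}\label{sec sheaves}

Throughout this section $F$ is admissible and generates a Lagrangian $L$ that is Hamiltonian isotopic to the zero section.

\subsection{Preliminaries}

We work in bounded derived categories of sheaves of $\K$-vector spaces \cite{KS}. For a complex $\cA$ on $X\times\R$, let $\cA\sh c$ be the translate whose stalk at $(x,t)$ is $\cA_{(x,t-c)}$. Define
$$\cF=\mathrm R\varpi_!\,\K_{\{F\leq t\}},\qquad\varpi\colon E\times\R\to T\times\R,\quad\varpi(q,\eta,t)=(q,t).$$
Its stalk at $(q,t)$ has cohomology $H_c^*(\{F(q,\cdot)\leq t\})$. Thus $\cF=0$ for $t\ll0$, and the Thom class identifies $\cF$ with the constant sheaf $\K[-\nu]$ for $t\gg0$. Restriction to the closed subset $\{F\leq t-c\}$ defines morphisms
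$$\tau_c\colon\cF\to\cF\sh c,\qquad c\geq0,$$
with $\tau_{c'}\circ\tau_c=\tau_{c+c'}$; we do not indicate translations of morphisms. The same applies to any complex defined by sublevel sets, and by functoriality to its truncations. Such a complex is called \textbf{$c$-torsion} if $\tau_c=0$.

The next lemma is standard; cf.\ \cite{Gui,GV}. It is the only place where we use that $L$ is embedded.

\begin{lemma}\label{lem hom}
For $c\geq0$ we have $\Hom(\cF,\cF\sh c)=\K\cdot\tau_c$. In particular, such a morphism is determined by its restriction to $t\gg0$.
\end{lemma}

\begin{proof}
As in Section \ref{sec gf}, we may replace $\{F\leq t\}$ by $\{F\leq t,\ |\eta^-|<r_0\}$, on whose closure $\varpi$ is proper. Along $|\eta^-|=r_0$, both $dt-dF$ and $d|\eta^-|$ are positive on the vector $\eta^-$, so this boundary contributes no covector that vanishes on the fibres. By \cite[5.4.4, 5.4.14]{KS}, the microsupport of $\cF$ lies, away from the zero section, in the cone over a Legendrian lift of $-L$.

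Choose a compactly supported Hamiltonian isotopy taking $-L$ to the zero section. By \cite{GKS}, its homogeneous lift is quantized by an autoequivalence of the derived category of $T\times\R$. This equivalence commutes with translations in $t$, moves microsupports by the lift, and does not change $\cF$ for $|t|\gg0$. The image of $\cF$ therefore has microsupport in the positive conormal of some $T\times\{t_0\}$, together with the zero section. Hence it is $\K_{T\times[t_0,\infty)}[-\nu]$, and the Hom space is one-dimensional. Finally, $\tau_c$ is the identity for $t\gg0$.
\end{proof}

Set $h=4n+2$. The following is a form of the ghost lemma \cite{Chr}.

\begin{lemma}\label{lem ghost}
On a manifold of dimension at most $4n$, we have $\operatorname{Ext}^i=0$ between sheaves for $i\geq h$. Moreover, any composition of $h$ morphisms of bounded complexes, each vanishing on cohomology sheaves, is zero.
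\end{lemma}

\begin{proof}
Over a field flabby sheaves are injective, so every sheaf has injective dimension at most $4n+1$ \cite[Exercise II.10, Proposition 3.2.2]{KS}. We show by induction that $e+1$ morphisms suffice if the cohomology sheaves of the last target $\cB$ have injective dimension at most $e$.

A morphism into a sum of shifted injectives is determined by its effect on cohomology, which settles the case $e=0$. For $e>0$, map $\cB$ to such a sum, injectively on cohomology, and let $\cB'\to\cB$ be the fibre. The cohomology sheaves of $\cB'$ have injective dimension at most $e-1$, and the last morphism lifts to $\cB'$. Composing this lift with the preceding morphism leaves $e$ morphisms that vanish on cohomology and end in $\cB'$.
\end{proof}

Our Crofton inequality uses the functions
$$g_s(x)=\sum_{j=1}^{2n}\operatorname{Im}(\bar s_je^{ix_j}),\qquad s\in\mathbb C^{2n},\ x\in\R^{2n}.$$
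They satisfy $|g_s|\leq\sqrt{2n}\,|s|$ and $|dg_s|\leq|s|$.

\begin{lemma}\label{lem crofton}
Let $A\subseteq L$ be a Borel set and $0<r\leq1$. Suppose that $A$ meets $\{\xi=\xi_0+dg_s(q)\}$ for almost every $|s|\leq r$, or that $A$ meets $\{q=q_0+dg_s(\xi)\}$ for almost every $|s|\leq r$. Then $\vol(A)\geq c_nr^{2n}$, with $c_n>0$ depending only on $n$.
\end{lemma}

\begin{proof}
Put $(x,y)=(q,\xi-\xi_0)$ in the first case and $(x,y)=(\xi,q-q_0)$ in the second. Let $A'$ be the part of $A$ where $|y|\leq r$. The equation $y=dg_s(x)$ holds exactly when $s_j=(y_j+iv_j)e^{ix_j}$ for some $v\in\R^{2n}$. This formula defines a map $A'\times\{|v|\leq r\}\to\mathbb C^{2n}$ whose differential has norm at most $2$ and whose image contains almost all of the ball of radius $r$. Now apply the area formula.
\end{proof}

\subsection{Volume and the Spectral Norm}

\begin{theorem}\label{thm gamma}
There is a constant $C$, depending only on $n$, such that $\gamma(F)\leq C\cdot\vol(L)$.
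\end{theorem}

\begin{proof}
Let $\cG$ be the complex on $V^*\times T\times\R\ni(\xi,q,t)$ obtained by pushing forward, with compact supports along $(y,\eta)\in V\times W$, the constant sheaf on
\begin{equation}\label{eq G}
\{F(q+y,\eta)-\xi(y)\leq t\}.
\end{equation}
For locally closed $U\subseteq V^*$, let $\cF_U$ be the compactly supported push-forward of $\cG[2n]|_{U\times T\times\R}$ to $T\times\R$. If $y\neq0$, the $\xi$ that satisfy \eqref{eq G} form a closed half-space, which has no compactly supported cohomology. Hence $\cF_{V^*}\cong\cF$, compatibly with $\tau_c$.

\medskip\noindent\emph{Step 1: a sphere that carries little.}
Suppose that $\tau_1$ is non-zero on the cohomology of the stalk of $\cG$ at $(\xi_0,q,t)$. For $|s|\leq 1/(2\sqrt{2n})$ put
$$\Psi_s(y,\eta)=F(q+y,\eta)-\xi_0(y)-g_s(q+y).$$
The inclusions $\{\Psi_0\leq t-1\}\subseteq\{\Psi_s\leq t-\frac12\}\subseteq\{\Psi_0\leq t\}$ show that the middle set has non-zero compactly supported cohomology.

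It follows that $\Psi_s$ has a critical point. Indeed, $|d\Psi_s|$ is periodic in $y$ and tends to infinity with $\eta$. Without critical points it would be bounded away from zero, and the sublevel sets would be products with a closed half-line. Thus $L$ meets $\{\xi=\xi_0+dg_s(q)\}$ for all these $s$. By Lemma \ref{lem crofton},
$$\vol\big(L\cap\{|\xi-\xi_0|\leq1\}\big)\geq v_0$$
for a constant $v_0>0$ depending only on $n$.

The shells $\{R-1\leq|\xi|\leq R+1\}$ with $R=3,6,9,\dots$ are disjoint. So for some $R\leq3+3\vol(L)/v_0$, the part of $L$ in the shell has volume less than $v_0$. Then $\tau_1$ vanishes on the cohomology sheaves of $\cG$ over the sphere $S=\{|\xi|=R\}$. By Lemma \ref{lem ghost}, the restriction of $\cG$ to $S\times T\times\R$ is $h$-torsion, and hence so is $\cF_S$.

\medskip\noindent\emph{Step 2: discarding the exterior.}
Let $U=\{|\xi|<R\}$ and $U'=\{|\xi|>R\}$. There is a distinguished triangle
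$$\cF_U\oplus\cF_{U'}\xrightarrow{(\iota,\iota')}\cF\longrightarrow\cF_S\xrightarrow{+1},$$
whose morphisms commute with $\tau_c$. Since $\cF_S$ is $h$-torsion, we can write $\tau_h=\iota u+\iota'u'$ with $u\colon\cF\to\cF_U\sh h$ and $u'\colon\cF\to\cF_{U'}\sh h$. By Lemma \ref{lem hom}, $\iota'u'$ is a multiple of $\tau_h$.

Restrict to a level $t\gg0$, pull back to the cover $V\to T$, and take compactly supported cohomology. This functor does not kill $\tau_h$. It does kill $\cF_{U'}\sh h$: in the variables $(q+y,\eta,\xi,y)$, the set \eqref{eq G} is a bundle of closed half-spaces in $y$, because $\xi\neq0$. Therefore $\iota'u'=0$ and $\tau_h=\iota u$.

\medskip\noindent\emph{Step 3: translations.}
Let $\lambda$ be one of the standard generators of $\Pi$, and define maps $[0,1]\times T\times\R\to T\times\R$ by
$$\alpha(s,q,t)=(q,t),\qquad\beta(s,q,t)=(q+s\lambda,t).$$
After the substitution $y\mapsto y-s\lambda$, the complex $\beta^{-1}\cF_U\sh{2\pi R}$ is defined by the set
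$$\{F(q+y,\eta)-\xi(y)\leq t-2\pi R-s\xi(\lambda),\ \xi\in U\}.$$
Since $|\xi(\lambda)|\leq2\pi R$, this is a closed subset of the set defining $\alpha^{-1}\cF_U$. Composing the resulting restriction morphism with $u$ and $\iota$ gives
$$\phi\colon\alpha^{-1}\cF\longrightarrow\beta^{-1}\cF\sh e,\qquad e=h+2\pi R .$$
At $s=0$ it equals $\tau_e$. For $t\gg0$ both sides are the constant sheaf $\K[-\nu]$, so there $\phi$ is the identity for all $s$. By Lemma \ref{lem hom}, $\phi$ equals $\tau_e$ at $s=1$ too.

For a complex $\cB$ on $S^1\times T\times\R$ and the quotient map $\sigma$ induced by $[0,1]\to S^1$, there is a triangle $\cB\to\sigma_*\sigma^{-1}\cB\to\cB|_{s=0}$, whose second arrow is the difference of the two end values. Hence $\phi$ descends to $S^1\times T\times\R$. Composing the descended morphisms for the $2n$ generators, and using the coordinates $q$ and $q+\sum_js_j\lambda_j$, we obtain
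$$\pr_1^{-1}\cF\longrightarrow\pr_2^{-1}\cF\sh{2ne}\quad\text{on }T\times T\times\R,$$
equal to the identity for $t\gg0$.

Taking cohomology over $T\times T\times\{t\}$ gives maps
$$H^*(F,t)\otimes H^*(T)\longrightarrow H^*(T)\otimes H^*(F,t-2ne).$$
They commute with restriction from a level $t'>t$. Indeed, for both complexes the cohomology over $T\times T\times[t,t']$ maps isomorphically to that over $T\times T\times\{t'\}$, and the induced map to level $t$ is the restriction. For large $t$ the class $(o\cdot\theta)\otimes1$ is sent to $o\otimes\theta$. The former vanishes for $t<c_+(F)$, so $c_-(F)\geq c_+(F)-2ne$. This means
$$\gamma(F)\leq2n(h+2\pi R).$$
Since $L$ projects onto $T$, we have $\vol(L)\geq\vol(T)$, and the theorem follows from the bound on $R$.
\end{proof}

\subsection{Volume and Degree}

\begin{theorem}\label{thm degree}
For every $\varepsilon>0$ there is a $v>0$, depending only on $n$ and $\varepsilon$, with the following property. Let $Z$ be a manifold and $f\colon Z\to T\times\R$ a continuous map such that
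$$\tau_\varepsilon\colon H_c^{j_0}(Z;f^{-1}\cF)\longrightarrow H^{j_0}_c(Z;f^{-1}(\cF\sh\varepsilon))$$
is non-zero. Then $\vol(L)\geq v\cdot(\nu-j_0)$.
\end{theorem}

\begin{proof}
Fix $j$ with $j_0\leq j<\nu$ and consider the truncation triangle
$$\cA=\cF^{\leq j}\xrightarrow{\ \iota\ }\cF\longrightarrow\cB=\cF^{>j}\xrightarrow{\ \kappa\ }\cA[1].$$
Since $f^{-1}\cB$ has no compactly supported cohomology in degrees $\leq j$, the hypothesis implies that $\cA$ is not $\varepsilon$-torsion. Put $\delta=\varepsilon/2h$. We claim that
\begin{equation}\label{eq window}
\tau_\delta\neq0\ \text{ on }\ \mathcal H^i(\cF)\ \text{ for some }\ i\in(j,j+h].
\end{equation}
Assume the contrary. Then $\cB^{\leq j+h}$ is $h\delta$-torsion by Lemma \ref{lem ghost}, so $\tau_{h\delta}\circ\kappa=\kappa\circ\tau_{h\delta}$ vanishes on $\cB^{\leq j+h}$. It therefore factors through $\cF^{>j+h}$. But $\Hom(\cF^{>j+h},\cA\sh{h\delta}[1])=0$ by the vanishing of high Ext groups. Thus $\tau_{h\delta}\circ\kappa=0$, and there is a morphism $u\colon\cF\to\cA\sh{h\delta}$ with $u\iota=\tau_{h\delta}$.

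As $j<\nu$, the complex $\cA$ vanishes for $t\gg0$, and Lemma \ref{lem hom} gives $\iota u=0$. On $\cA$ we get
$$\tau_\varepsilon=u\iota u\iota=0,$$
a contradiction. This proves \eqref{eq window}.

Choose a point $(q_0,t)$ at which $\tau_\delta$ is non-zero on the stalk of $\mathcal H^i(\cF)$. For $|s|\leq r:=\min\{1,\delta/(2\sqrt{2n})\}$ define
$$\Psi_s(y,\xi,\eta)=F(q_0+y,\eta)-\xi(y)+g_s(\xi)\quad\text{on }V\times V^*\times W .$$
Integrating over $\xi$ as before gives
$$H_c^{i+2n}(\{\Psi_0\leq t\})\cong H^i_c(\{F(q_0,\cdot)\leq t\}),$$
naturally in $t$. Since $|\Psi_s-\Psi_0|\leq\delta/2$, it follows that $H_c^{i+2n}(\{\Psi_s\leq t-\delta/2\})\neq0$.

The function $\Psi_s$ differs from a non-degenerate quadratic form by a function that is bounded together with its differential, so Morse theory applies to it. It is Morse for almost every $s$ by Sard's theorem, because $0$ is a regular value of $\partial_\eta F$ and $s\mapsto dg_s(\xi)$ is onto. For such $s$ it has a critical point of index $i+2n$. This is a point of $L$ with $q=q_0+dg_s(\xi)$. Restricting the Hessian to $W$, which has codimension $4n$, shows that $|\mu-i|\leq2n$ at this point. Lemma \ref{lem crofton} now yields
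$$\vol\big(\{j-2n<\mu\leq j+h+2n\}\big)\geq c_nr^{2n}.$$
We sum over $j_0\leq j<\nu$. Each point of $L$ is counted at most $h+4n$ times, so $v=c_nr^{2n}/(h+4n)$ works.
\end{proof}

\section{Iteration and the Equivariant Thom Class}

Let $F$ be admissible. The goal of this section is the following result.

\begin{proposition}\label{prop key}
Assume that $c_-(F_m)>m\,c_-(F)$ for some odd $m$, where the spectral invariants are taken over $\mathbb Q$. Then there are $\varepsilon,\rho>0$ such that for every sufficiently large prime $p$ the restriction
$$H^j(F_p,t;\Fp)\longrightarrow H^j(F_p,t-\varepsilon;\Fp)$$
is non-zero for some $t\in\R$ and some $j\leq\nu_p-\rho p$.
\end{proposition}

We fix such an $m$, necessarily $m\geq3$, and let $p>m$ be prime. The group $G=\Z/p$ acts on $E_p$ and $W_p$ by cyclic shifts, preserving $F_p$ and $Q_p$.

\subsection{Families of Packings}

A \textbf{block} is a subset $B_i=\{i,\dots,i+m-1\}$ of $G$. A \textbf{packing} is an $x\in[0,1]^G$ such that the blocks $B_i$ of positive weight $x_i$ are pairwise disjoint. Its \textbf{defect} $D(x)$ is the number of elements of $G$ that lie in no block of weight $1$. Let $J_r$ be the join of $r$ copies of $G$. It is a free, $(r-2)$-connected $G$-complex of dimension $r-1$, so it can serve as the $(r-1)$-skeleton of $EG$.

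\begin{lemma}\label{lem packing}
For every $r\geq1$ there is a continuous $G$-map from $J_r$ to the space of packings of defect at most $3mr$.
\end{lemma}

\begin{proof}
Represent the indices by $i\in\{1-m,\dots,p-m\}$. Let $x^0$ have weight $1$ at the non-negative multiples of $m$ and weight $0$ elsewhere. Its translates define the map on $J_1=G$.

The complex $J_{r+1}$ arises from $J_r$ by attaching one cone over $J_r$ for each element of $G$, and $G$ permutes these cones freely. It therefore suffices to contract all packings to $x^0$, continuously and raising the defect by at most $3m$. With $\chi(y)=\min\{1,\max\{0,y\}\}$ put
$$x_i(s)=\big(1-\chi(s-i)\big)\,x_i+\chi(s-i-m)\,x_i^0,\qquad s\in[1-m,p+1].$$
This path runs from $x$ to $x^0$. A block $B_i$ of $x^0$ receives weight only when $s>i+m$. By then all blocks of $x$ with index at most $i+m-1$ have lost their weight, and these include every block that meets $B_i$. So $x(s)$ is a packing.

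Let $0\leq a\leq p-m$. If $a\leq s-m-1$, then $a$ lies in a block of $x^0$ that has reached weight $1$. If $a\geq s+m-1$, then no block containing $a$ has changed its weight. These two cases cover all but at most $3m$ elements of $G$.
\end{proof}

For a block $B$ and $z\in E_p$, let $z_B\in E_m$ consist of the entries of $z$ indexed by $B$. Let $U_B\subseteq W_p$ be the space of vectors supported in $B$ and annihilated by $q_m$; it is a copy of $W_m$. Lemma \ref{lem comp}(i) and (ii) give, for the associated bilinear forms,
\begin{equation}\label{eq orth}
Q_p(v,z)=Q_m(v,z_B),\qquad v\in U_B,\ z\in E_p,
\end{equation}
where $E_k$ is mapped to $W_k$ by the projection. Thus the $U_B$ of disjoint blocks are $Q_p$-orthogonal, and the $U_B$-component of $z$ is the class of $z_B$. From now on, projections and orthogonality refer to the forms $Q_k$, and negative subspaces carry the norm $\sqrt{-Q_k}$.

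Fix an orthogonal splitting $W_m=N\oplus N^+$ into a negative and a positive subspace, and let $U_B=N_B\oplus N_B^+$ be its copy. A maximal negative subspace $M\subseteq W_p$ is \textbf{adapted} to $B$ if it contains $N_B$ and is orthogonal to $N_B^+$. Fix also a $G$-invariant maximal negative subspace $M_0\subseteq W_p$.

\begin{lemma}\label{lem adapted}
There is a continuous $G$-equivariant family $M(x)$ of maximal negative subspaces of $W_p$, indexed by the packings, such that $M(0)=M_0$ and $M(x)$ is adapted to every block of weight at least $1/2$.
\end{lemma}

\begin{proof}
Maximal negative subspaces are the graphs of strict contractions $A\colon M_0\to M_0^\perp$. These form a convex set, and being adapted to a block is an affine condition on $A$. By \eqref{eq orth}, for every family $\cS$ of disjoint blocks there is an $A_\cS$ adapted to all its members. Since $p$ is prime, $G$ acts freely on the non-empty families. We can therefore choose the $A_\cS$ equivariantly, with $A_\emptyset=0$. Let $M(x)$ be the graph of
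\[
2\int_0^{1/2}A_{\{B_i\,\mid\,x_i>s\}}\,ds .\qedhere
\]
\end{proof}

\subsection{The Persistent Class}

We use a model of Eilenberg--MacLane spaces in which products are strictly symmetric. For a Euclidean space $M$, let $K(M)$ be the reduced free $\Fp$-module on the sphere $M\cup\{\infty\}$, based at $\infty$ and topologized as in \cite{McC}. It is a $K(\Fp,\dim M)$, and the map $v\mapsto[v]$ from the sphere represents a generator. Let $K^\circ(M)$ be the submodule generated by the complement of the open unit ball; it is contractible. Bilinear extension of $(v,v')\mapsto v+v'$ gives a continuous, associative and commutative product
$$\wedge\colon K(M)\times K(M')\longrightarrow K(M\oplus M'),$$
which takes values in $K^\circ$ as soon as one factor lies in $K^\circ$.

\begin{proof}[Proof of Proposition \ref{prop key}]
Choose $a_0<a_1$ such that $a_0>c_-(F)$ is a regular value of $F$ and $ma_1<c_-(F_m)$ is a regular value of $F_m$. The integral cohomology at these two levels is finitely generated. The Thom class has infinite order at the first level and finite order at the second. Hence, for all large $p$,
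\begin{equation}\label{eq modp}
\theta\neq0\ \text{ in }H^*(F,a_0;\Fp),\qquad\theta=0\ \text{ in }H^*(F_m,ma_1;\Fp).
\end{equation}
From now on the coefficients are $\Fp$. Let $\theta_G\in H_G^{\nu_p}(E_p,E_p^{-\infty})$ be the pull-back of the equivariant Thom class of $M_0$ under $\pr_{M_0}$.

\medskip\noindent\emph{Step 1: $\theta_G$ is non-zero at the level $pa_0$.}
The diagonal $\Delta\colon E\to E_p$ maps into the fixed set, and $F_p\circ\Delta=pF$. The map $\pr_{M_0}\circ\Delta$ is the projection onto $M_0^G$, which is a maximal negative subspace of $(W_p)^G\cong W$. Therefore
$$\Delta^*\theta_G=\pm\, e\otimes\theta\in H^*(BG)\otimes H^*(E,E^{-\infty}),$$
where $e$ is the Euler class of $M_0/M_0^G$. This representation is a sum of non-trivial characters, so $e\neq0$. The claim follows from \eqref{eq modp}.

\medskip\noindent\emph{Step 2: over $J_r$, the class $\theta_G$ vanishes at a higher level.}
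Choose $\ell>0$, independent of $p$, so large that $-\ell$ lies below $ma_1$ and below all critical values of $F_m$, and that $|\pr_N|\geq1$ on $E_m^{-\ell}$. The map $z\mapsto[\pr_Nz]$ from $(E_m,E_m^{-\ell})$ to $(K(N),K^\circ(N))$ represents $\theta$. By \eqref{eq modp} and homotopy extension there is a homotopy $\vartheta_s\colon E_m\to K(N)$, $s\in[0,1]$, with
$$\vartheta_s=[\pr_N]\ \text{ for }s\leq\tfrac12,\qquad\vartheta_s(E_m^{-\ell})\subseteq K^\circ(N)\ \text{ for all }s,\qquad\vartheta_1(E_m^{ma_1})\subseteq K^\circ(N).$$

Given a packing $x$, write $x_B$ for the weight of $B$, and let $\cS$ be the family of blocks with $x_B\geq1/2$. By Lemma \ref{lem adapted},
$$M(x)=\bigoplus_{B\in\cS}N_B\oplus M',$$
where $M'$ is a maximal negative subspace of $\big(\bigoplus_{B\in\cS}U_B\big)^\perp$. Define
$$\Theta(x,z)=\Big(\bigwedge_{B\in\cS}\vartheta_{x_B}(z_B)\Big)\wedge[\pr_{M'}z]\ \in\ K(M(x))\cong K(M_0).$$
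The last identification is induced by the projection $M(x)\to M_0$. This projection does not decrease norms, so it maps $K^\circ$ into $K^\circ$. If $x_B=1/2$, then $\vartheta_{x_B}(z_B)=[\pr_{N_B}z]$ by \eqref{eq orth}, and the formula gives the same value whether or not $B$ is included in $\cS$. Hence $\Theta$ is continuous. It is $G$-equivariant, and $\Theta(0,z)=[\pr_{M_0}z]$.

Suppose that $\Theta(x,z)\notin K^\circ(M_0)$. Then no factor lies in $K^\circ$. So $F_m(z_B)>ma_1$ for the blocks of weight $1$, and $F_m(z_B)>-\ell$ for the other blocks of $\cS$. Moreover, the component $z'$ of $z$ orthogonal to all $U_B$, $B\in\cS$, satisfies
$$Q_p(z')\geq-|\pr_{M'}z|^2>-1 .$$
Writing $F=Q+b$ and using \eqref{eq orth}, we obtain
\begin{equation}\label{eq level}
F_p(z)=\sum_{B\in\cS}F_m(z_B)+Q_p(z')+\sum_{i\notin\bigcup\cS}b(z_i)\ >\ pa_1-C_1D(x)-1,
\end{equation}
where $C_1=|a_1|+\ell+\sup|b|$ does not depend on $p$. Set
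$$\kappa=\frac{a_1-a_0}2,\qquad\rho=\frac{\kappa}{4mC_1},\qquad r=\lceil\rho p\rceil,\qquad t_1=pa_0+\kappa p .$$
For large $p$ we have $3mrC_1+1\leq\kappa p$. Combining $\Theta$ with Lemma \ref{lem packing} gives a $G$-map $J_r\times E_p\to K(M_0)$. By \eqref{eq level} it sends $J_r\times E_p^{t_1}$ into $K^\circ(M_0)$.

Scaling the packing down to $0$ deforms this map equivariantly into $[\pr_{M_0}]$. Since always $D\leq p$, inequality \eqref{eq level} shows that $J_r\times E_p^{-\infty}$ stays in $K^\circ(M_0)$ during the deformation. The pair $(K(M_0),K^\circ(M_0))$ has no cohomology below degree $\nu_p$ and has cohomology $\Fp$ in that degree. So its fundamental class has a unique equivariant extension, and $[\pr_{M_0}]$ pulls this extension back to $\theta_G$. We conclude that
\begin{equation}\label{eq vanish}
\theta_G=0\quad\text{in}\quad H^*_G\big(J_r\times E_p^{t_1},\,J_r\times E_p^{-\infty}\big).
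\end{equation}

\medskip\noindent\emph{Step 3: descending from $t_1$ to $pa_0$.}
Let $\mathrm{Fil}^s$ be the filtration of $H_G^{\nu_p}(E_p^t,E_p^{-\infty})$ given by the Serre spectral sequence of the Borel construction. The quotient $\mathrm{Fil}^s/\mathrm{Fil}^{s+1}$ is a subquotient of $H^s\big(G;H^{\nu_p-s}(F_p,t)\big)$, naturally in $t$, and $\mathrm{Fil}^{\nu_p+1}=0$. By \eqref{eq vanish}, $\theta_G$ lies in $\mathrm{Fil}^r$ at the level $t_1$.

Put $\varepsilon=\kappa/(\nu+n)$, so that $(\nu_p+1)\varepsilon\leq\kappa p$. Suppose that $H^j(F_p,t)\to H^j(F_p,t-\varepsilon)$ vanishes for all $t$ and all $j\leq\nu_p-r$. Then lowering the level by $\varepsilon$ maps $\mathrm{Fil}^s$ into $\mathrm{Fil}^{s+1}$ for every $s\geq r$. After $\nu_p+1$ such steps $\theta_G$ is zero, and the level is still at least $pa_0$. This contradicts Step 1.
\end{proof}

\section{Main Theorem}

\subsection{Consequences and an Example}

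Measure with a constant metric compatible with $\omega$; this changes volumes by bounded factors only. The singular values of $d\varphi^k$ then come in pairs $\lambda_i,\lambda_i^{-1}$ with $\lambda_i\geq1$, and the volume density of the graph is $\prod_{i=1}^n(\lambda_i+\lambda_i^{-1})$. Hence
$$\int_T\big\Vert{\textstyle\bigwedge^n}d\varphi^k\big\Vert\ \leq\ \vol\big(\gr(\varphi^k)\big)\ \leq\ 2^n\int_T\big\Vert{\textstyle\bigwedge^n}d\varphi^k\big\Vert ,$$
so the two formulations of the Main Theorem are equivalent. The norm of $\bigwedge^nd\varphi^k$ is at most a constant times the sum of the Jacobians of $\varphi^k$ along the coordinate $n$-planes. By Fubini's theorem, the Main Theorem therefore implies:

\begin{corollary}\label{cor}
Let $\varphi\neq\id$ be a Hamiltonian diffeomorphism of $T$. There is a $c>0$ such that for every $k\geq1$ some translate $Y_k$ of a coordinate $n$-torus satisfies $\vol(\varphi^k(Y_k))\geq ck$.
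\end{corollary}

To see that the rate is optimal, let $\varphi$ be the time-one map of $H(q)=\cos q^1$, where $q^1$ is the first coordinate. Then $\varphi^k(q)=q-k\sin(q^1)X$ for a constant vector $X$. Thus $d\varphi^k-\id$ has rank at most one and norm $O(k)$, and $\vol(\gr(\varphi^k))=O(k)$. Translations show that the theorem fails for general symplectomorphisms isotopic to the identity.

\subsection{Proof of the Main Theorem}

\begin{proof}
The volume of $\gr(\varphi^k)$ is at least $\vol(T)$, and it changes by a bounded factor when $k$ is replaced by $k+1$. It therefore suffices to bound $\vol(L(\varphi^k))$ from below for large odd $k$. Let $F$ be admissible and generate $L(\varphi)$. Spectral invariants are taken over $\mathbb Q$. Since $\varphi\neq\id$, we have $\gamma(F)>0$.

Suppose first that $c_-(F_k)\leq k\,c_-(F)$ and $c_-(-F_k)\leq k\,c_-(-F)$ for all odd $k$. Then Theorem \ref{thm gamma} gives
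$$C\cdot\vol(L(\varphi^k))\geq\gamma(F_k)=-c_-(-F_k)-c_-(F_k)\geq k\,\gamma(F),$$
and we are done.

Otherwise one of the two inequalities fails for some odd $m$. Replacing $(\varphi,F)$ by $(\varphi^{-1},-F)$ does not change the volumes of the graphs, so we may assume $c_-(F_m)>m\,c_-(F)$. Let $\varepsilon$ and $\rho$ be given by Proposition \ref{prop key}. By the prime number theorem, for every large odd $k$ there is a prime $p$ with
$$k<p\leq k+\frac{\rho k}{2(\nu+n)} .$$
Over $\K=\Fp$, we obtain a level $t$ and a degree $j_0$ such that $H^{j_0}(F_p,t)\to H^{j_0}(F_p,t-\varepsilon)$ is non-zero and
$$j_0\leq\nu_p-\rho p=\nu_k+(p-k)(\nu+n)-\rho p\leq\nu_k-\frac{\rho k}2 .$$

Apply Lemma \ref{lem comp}(ii) to the block of the first $k$ entries. It identifies $E_p$ with $Z\times W_k$, where $Z=(V^{p-k+1}/\Pi)\times W^{p-k}$, in such a way that
$$F_p(\zeta,\eta)=F_k(q(\zeta),\eta)+g(\zeta),\qquad\zeta\in Z,\ \eta\in W_k .$$
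Here $q(\zeta)\in T$ is the first entry of $\zeta$ and $g\colon Z\to\R$ is smooth. Let $\cF$ be the complex associated with $F_k$, and put $f(\zeta)=(q(\zeta),t-g(\zeta))$. By base change,
$$H^*(F_p,t)\cong H_c^*(Z;f^{-1}\cF),\qquad H^*(F_p,t-\varepsilon)\cong H^*_c(Z;f^{-1}(\cF\sh\varepsilon)),$$
and the restriction map corresponds to $\tau_\varepsilon$. Theorem \ref{thm degree}, applied to $F_k$, now gives
$$\vol(L(\varphi^k))\geq v\cdot(\nu_k-j_0)\geq\frac{v\rho}2\,k .$$
Neither $v$ nor $\rho$ depends on $k$ or $p$, and the proof is complete.
\end{proof}

\end{document}
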